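# Two-Query Agreement Tests Cannot Reach the Sliding Scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that two-query PCPs built from direct product tests and low degree tests cannot have both inverse polynomial soundness error and short answers, unless NP has subexponential-time algorithms. This holds for every set system, every field and every polynomial-time reduction.

In such a PCP each query returns a local view of a set of variables, and the verifier checks that two views agree. Suppose that the instance $G$ has size $N$, and that every view consists of at most $D$ polynomials of degree at most $D$ in a constant number of variables. The views may overlap in any pattern and may be subject to arbitrary predicates. For $D=N^{o(1)}$ and every $\delta>0$ we distinguish
$$\mathrm{val}(G)=1\qquad\text{from}\qquad \mathrm{val}(G)<N^{-\delta}$$
in deterministic time $2^{N^\delta}$. The condition on $D$ is sharp: for every $\alpha>0$ there is a $\delta>0$ for which the problem with $D=N^\alpha$ is NP-hard.

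The key step is a theorem about codes defined by low degree constraints on an arbitrary incidence structure. It bounds, by $N^{o(1)}$, the number of symbols needed to determine a codeword at most of the points reached by a short random walk. We prove it by a polynomial method that multiplies codewords, and so needs no ambient space.

## 1 Introduction

A two-query PCP usually spreads an assignment over many overlapping local views. A view may list the values of $k$ variables, or it may describe a polynomial on a line or a plane. Each view is required to satisfy the constraints that it can see. The verifier reads two views and accepts if they agree on variables they share. Soundness rests on an agreement theorem, which says that views that agree with probability $\varepsilon$ must be correlated with a global assignment.

The question is how small $\varepsilon$ can be. The sliding scale conjecture of Bellare, Goldwasser, Lund and Russell [BGLR93] predicts PCPs with a constant number of queries, polynomial size, answers of $O(\log n)$ bits and error $n^{-\Omega(1)}$. Many applications to hardness of approximation need exactly two queries, as in the projection games conjecture of Moshkovitz [Mos15]. Two-query PCPs with error $n^{-\Omega(1)}$ exist, but their answers have $n^{\Omega(1)}$ bits [RS97, AS03, MR10, DH13].

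A natural plan is to shorten the answers by derandomizing an agreement test. On the combinatorial side, Dikstein, Dinur and Lubotzky [DDL24] and Bafna, Lifshitz and Minzer [BLM24] built set systems of linear size with a two-query test in the low acceptance regime. The open questions of [DDL24] suggest approaching the sliding scale by improving the parameters of this test and embedding hard instances into the set system. Such embeddings have since produced quasi-linear PCPs [BMVY25, DDHS26]. On the algebraic side, Moshkovitz [Mos17] showed that the conjecture would follow from derandomizing a certain low degree test.

We prove that with two queries this plan cannot be completed on either side, or by combining them.

### 1.1 Results

An *agreement game* is a graph in which each vertex $v$ has a set of variables $X_v$ and a set $\Sigma_v\subseteq\mathbb F^{X_v}$ of allowed labels. Each edge asks that the labels of its endpoints agree on a specified set of common variables. The game has *type* $(w,D)$ if each $X_v$ is a union of at most $D$ *patches*, where a patch is a set of variables placed at points of $\mathbb F^w$, and every allowed label is a polynomial of degree at most $D$ on each patch. The formal definitions are in Section 3. Some examples follow.

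- A direct product test on any family of $k$-sets, with any predicates, has type $(1,k)$: take each variable to be a patch. The same holds for the game of any robust PCP with $k$ queries. This covers [IKW12, DM11, MR10, DH13, BMVY25].
- A test of degree $D$ polynomials on lines, curves, planes or parametrized varieties of bounded dimension has type $(O(1),D)$. Views may be compared at a point, at a tuple of points or on a subvariety.
- A $t$-fold parallel repetition of a game of type $(w,D)$, derandomized or not, has type $(w,tD)$.

**Theorem 1.1.** For every integer $w\ge1$ and every $\delta>0$ there are $\alpha>0$ and a deterministic algorithm such that the following holds. Given an agreement game $G$ of size $N$ and type $(w,D)$ with $D\le N^\alpha$, the algorithm distinguishes $\mathrm{val}(G)=1$ from $\mathrm{val}(G)<N^{-\delta}$ in time $O(2^{N^\delta})$.

**Corollary 1.2.** Suppose there is a polynomial-time reduction from 3SAT instances of size $n$ to agreement games of type $(O(1),n^{o(1)})$, with perfect completeness and soundness error $n^{-\Omega(1)}$. Then 3SAT can be solved in time $O(2^{n^\gamma})$ for every $\gamma>0$.

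The corollary restricts only the form of the output. The reduction need not be local, linear or black-box, and it may choose the test after seeing the formula. Answers may have $n^{o(1)}$ bits, far more than the conjecture allows. The conclusion is much stronger than the recent refutations of the Exponential Time Hypothesis, whose running times are $2^{n^{1-o(1)}}$ (see [MIT26]).

The threshold $D=n^{o(1)}$ cannot be raised. The PCPs of [MR10, DH13] have error $\varepsilon$ and type $(1,\mathrm{poly}(1/\varepsilon))$, and $\varepsilon$ may be any sufficiently small negative power of $n$.

Theorem 1.1 follows from a structure theorem for patches. Say that a set of variables $S$ *determines* $x$ if any two assignments that have degree at most $D$ on every patch and agree on $S$ also agree at $x$.

**Theorem 1.3** (Covering theorem). For every $w\ge1$ and $\varepsilon>0$ there is $\alpha>0$ such that the following holds for all large $N$. Consider a system of $w$-dimensional patches of size $N$ over any field, and let $D\le N^\alpha$. One can give each patch $P$ a list $\Lambda(P)$ of at most $N^\varepsilon$ sets, each of at most $N^\varepsilon$ variables, so that
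$$x\in P\cap P'\quad\Longrightarrow\quad\text{some } S\in\Lambda(P)\cap\Lambda(P')\text{ determines }x .$$

For direct product tests an elementary part of the proof gives a bound at all scales.

**Proposition 1.4.** Let $G$ be an agreement game of size $N$ with $|X_v|\le k$ for all $v$. For every integer $r\ge1$, one can distinguish $\mathrm{val}(G)=1$ from $\mathrm{val}(G)<(k+1)^{-2r}$ in time $N^{O(kN^{1/r})}$.

These results do not settle the sliding scale conjecture or the projection games conjecture. They leave open three or more queries, imperfect completeness, and two-query tests of other forms.

### 1.2 Proof overview

Call a game *$K$-consistent* if every set of at most $K$ variables has an assignment with which each vertex, separately, is compatible. A satisfiable game is $K$-consistent, and consistency can be checked by brute force. We show that an $N^\delta$-consistent game has value at least $N^{-\delta}$. It is enough that, with probability $N^{-\delta}$, the two ends of an edge choose the same small set of variables, and that this set determines everything they compare.

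**From single variables to edges.** Theorem 1.3 handles one compared variable at a time. An edge may compare many variables, and so it may need many sets from the lists. Guessing all of them is too expensive. A sunflower argument shows that it suffices to guess a constant number of them. These identify a small family that contains the rest.

**Short walks have small rank.** We cut each patch into cells that are Zariski dense in irreducible varieties, and walk from a variable to a cell to another variable. The main lemma says that after a constant number of steps from a start $c$, the walk is usually at a variable determined by a small set $S_c$.

Suppose instead that many cells near $c$ carry independent information. Let $f$ be a codeword that vanishes near some previously chosen starts, but not near $c$. Products $f^jg$, where $g$ is a codeword of low degree, vanish to order $j$ near the previous starts. A low degree polynomial cannot vanish to high order at a point of a cell without vanishing on the cell. So near $c$ these products stay linearly independent, even modulo terms of order $j$.

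It follows that raising the degree by a factor of about $j$ multiplies the dimension of the code by a fixed power of $N$. The dimension never exceeds $N$, so this can happen only a constant number of times.

**From walks to lists.** The entropy of the walk is at most $\ln N$, so some early step adds little entropy. At that step, two patches through a variable have overlapping distributions for the start $c$. By correlated sampling they agree on $c$ with noticeable probability. Repeating this on the uncovered triples $(P,x,P')$ produces the lists.

### 1.3 Related works

**PCPs with small error.** With a constant number of queries and polynomial alphabet, error $2^{-\log^{1-\eta}n}$ is achievable for every $\eta>0$ [DFKRS11]. With $\mathrm{poly}\log\log n$ queries one can reach $1/n$ [DHK15]. With two queries, Dikstein, Dinur, Hopkins and Singer [DDHS26] obtain quasi-linear size and inverse polylogarithmic error; see the account in [GJ26].

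**Limits of derandomization.** The closest earlier results are limitations on particular transformations. Feige and Kilian [FK95] showed that randomness-efficient parallel repetition fails for games of small degree. Moshkovitz, Ramnarayan and Yuen [MRY16] proved a further barrier of this kind. Dinur and Goldenberg [DG08] showed that the two-query direct product test has no global conclusion below acceptance $1/\mathrm{poly}(k)$. In [FK95, DG08] the provers cheat by agreeing on a few shared coordinates. Lemma 4.1 and Proposition 1.4 use that idea, together with the choice of a maximal kernel familiar from sunflower arguments [ALWZ21]. That idea alone does not apply to low degree tests, where a view with short description has polynomially many points. Handling these is the purpose of Theorem 1.3.

**Subexponential algorithms.** Splitting a game into parts that can be solved by enumeration is the approach of Arora, Barak and Steurer [ABS10] to unique games, and of Steurer [Ste10] to $d$-to-1 games. Their parts have few large eigenvalues. Ours have few degrees of freedom over $\mathbb F$. We use correlated sampling as in [Hol09].

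**The polynomial method.** Vanishing to high order is the basis of the method of multiplicities [DKSS13]. Our main lemma is related to the joints theorem of Guth and Katz [GK10]. It is also related to the bounds of Nadel [Nad91] and of Kollár, Miyaoka and Mori [KMM92] for varieties whose points are connected by curves of low degree. In our setting the patches need not belong to any algebraic family.

### 1.4 Open questions

Does Theorem 1.1 hold for all projection games with $\mathbb F_2$-linear projections and polynomial alphabet? This would include tests on subspaces of dimension $\Theta(\log N)$. Lemma 5.1 needs the dimension to be bounded.

Our $\alpha$ tends to zero very quickly with $\delta$. What is the smallest error that is NP-hard for games of type $(O(1),\log N)$?

Is there a similar obstruction for three queries? Our proof uses that only two vertices need to agree on a set.

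### 1.5 Organization

Section 2 contains preliminaries, and Section 3 defines patch systems and agreement games. Section 4 derives Theorem 1.1, Corollary 1.2 and Proposition 1.4, assuming Theorem 1.3. Section 5 proves the lemma on short walks. Section 6 proves Theorem 1.3.

## 2 Preliminaries

### Varieties

Varieties are closed subvarieties of $\overline{\mathbb F}^{\,w}$, where $\overline{\mathbb F}$ is the algebraic closure of $\mathbb F$. The degree of a polynomial is its total degree. We write $\mathfrak m_p$ for the ideal of polynomials vanishing at the point $p$.

**Fact 2.1** (Bézout's inequality; see [Hei83]). Let $Z$ be irreducible, and let $g$ be a polynomial of degree at most $d$ that is not identically zero on $Z$. The irreducible components of $Z\cap\{g=0\}$ have dimension $\dim Z-1$, and their degrees sum to at most $d\cdot\deg Z$.

**Claim 2.2.** Let $Z$ be irreducible of degree at most $\Delta$, let $p\in Z$, and let $j>d\Delta$. Let $f,g,h$ be polynomials with $f(p)\ne0$, $\deg g\le d$ and $h\in\mathfrak m_p^j$. If $fg=h$ on $Z$, then $g=0$ on $Z$.

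*Proof.* If $Z$ is a point this is clear. Otherwise suppose that $g$ is not identically zero on $Z$.

If $\dim Z\ge2$, choose a hyperplane through $p$ that contains neither $Z$ nor any component of $Z\cap\{g=0\}$. This is possible because all of these have positive dimension. Let $Z'$ be a component of the hyperplane section that passes through $p$. It has degree at most $\Delta$ and dimension $\dim Z-1$. Also $g$ is not identically zero on $Z'$, since otherwise $Z'$ would be a component of $Z\cap\{g=0\}$. So we may assume that $Z$ is a curve.

On the normalization of its projective closure, $g$ has at most $d\Delta$ poles counted with multiplicity, and hence at most $d\Delta$ zeros. At a point above $p$, the function $f$ is a unit and $h$ vanishes to order at least $j$. Thus $g$ vanishes to order at least $j>d\Delta$, a contradiction. ∎

### Information and sampling

Entropy $H$, mutual information $I$ and divergence $\mathrm{KL}$ use natural logarithms.

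**Fact 2.3.** For distributions $p,q$ on a finite set and $T>1$,
$$\Pr_{c\sim p}\big[p(c)>Tq(c)\big]\le\frac{\mathrm{KL}(p\|q)+1}{\ln T}.$$

*Proof.* Since $p\ln(q/p)\le q$, the negative part of $\ln(p/q)$ has expectation at most $1$. Apply Markov's inequality to the positive part. ∎

**Fact 2.4** (Correlated sampling). Any finite family of distributions $(p_i)$ on a finite set has a coupling $(c_i)$ such that $\Pr[c_i=c_{i'}=c]\ge\frac12\min(p_i(c),p_{i'}(c))$ for all $i,i',c$.

*Proof.* Draw a sequence of independent pairs $(c,t)$, with $c$ uniform in the set and $t$ uniform in $[0,1]$. Let $c_i$ come from the first pair with $t<p_i(c)$. The first pair accepted by $i$ or by $i'$ has value $c$ and is accepted by both with probability
$$\frac{\min(p_i(c),p_{i'}(c))}{\sum_{c'}\max(p_i(c'),p_{i'}(c'))}.$$
The denominator is at most $2$. ∎

## 3 Patch systems and agreement games

### 3.1 Patch systems

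**Definition 3.1** (Patch system). A $w$-dimensional patch system over $\mathbb F$ is a finite set $X$ of variables and a finite family of nonempty subsets $P\subseteq X$, called patches. Each patch comes with a map $\iota_P:P\to\mathbb F^w$. The system has *size* $N$ if $|X|\le N$ and $\sum_P|P|\le N$.

The maps $\iota_P$ are arbitrary. In particular, a variable may be placed at unrelated points in different patches.

A function $f$ has *degree at most $d$ on $P$* if $f|_P=\hat f\circ\iota_P$ for some polynomial $\hat f$ over $\mathbb F$ of degree at most $d$. Let $\mathcal C_d\subseteq\mathbb F^X$ be the linear space of functions that have degree at most $d$ on every patch. These spaces contain the constants, increase with $d$, and satisfy $\mathcal C_d\cdot\mathcal C_{d'}\subseteq\mathcal C_{d+d'}$ under pointwise multiplication.

**Definition 3.2** (Closure). For $S\subseteq X$ let
$$\mathrm{cl}_d(S)=\{x\in X:\ f(x)=0\text{ for every }f\in\mathcal C_d\text{ that vanishes on }S\}.$$

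Thus $S$ determines $x$, in the sense of Theorem 1.3, exactly when $x\in\mathrm{cl}_D(S)$. We use the following immediate properties.

1. If $S'\subseteq\mathrm{cl}_d(S)$ then $\mathrm{cl}_d(S')\subseteq\mathrm{cl}_d(S)$. Also $\mathrm{cl}_d(\emptyset)=\emptyset$.
2. If $d\le d'$ then $\mathrm{cl}_{d'}(S)\subseteq\mathrm{cl}_d(S)$.
3. The restriction of $\mathcal C_d$ to $\mathrm{cl}_d(S)$ has dimension at most $|S|$.
4. Every subset of a patch lies in $\mathrm{cl}_d(S)$ for some $S$ with $|S|\le(d+1)^w$.

### 3.2 Agreement games

**Definition 3.3** (Agreement game). An agreement game over a finite field $\mathbb F$ consists of a multigraph $(V,E)$ with the following data. Each vertex $v$ has a set of variables $X_v$ and a nonempty set $\Sigma_v\subseteq\mathbb F^{X_v}$. Each edge $e=uv$ has a set $T_e\subseteq X_u\cap X_v$. A labeling picks an element of $\Sigma_v$ for every $v$. It satisfies $e=uv$ if the labels of $u$ and $v$ agree on $T_e$. The value $\mathrm{val}(G)$ is the largest fraction of edges that a labeling satisfies.

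The game has *type* $(w,D)$ if each $X_v$ is given as a union of at most $D$ patches of dimension $w$, and each label in $\Sigma_v$ has degree at most $D$ on each of them. It has *size* $N$ if $|V|$, $|E|$, $|\mathbb F|$ and the total size of all patches are at most $N$, and each $\Sigma_v$ is given by a membership circuit of size at most $N$.

The patches of all vertices form a patch system on $X=\bigcup_vX_v$.

We always normalize a game as follows. For a variable $x$, consider the graph on $\{v:x\in X_v\}$ whose edges are those with $x\in T_e$. Replace $x$ by a separate copy for each connected component. This changes neither the value, the type nor the size. Afterwards, a labeling that satisfies all edges consists of the restrictions of a single function in $\mathcal C_D$.

**Definition 3.4** (Consistency). A game of type $(w,D)$ is *$K$-consistent* if for every $S\subseteq X$ with $|S|\le K$ there is $a:S\to\mathbb F$ such that
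$$\forall v\in V\ \ \exists f\in\mathcal C_D:\qquad f|_S=a\quad\text{and}\quad f|_{X_v}\in\Sigma_v .$$

**Claim 3.5.** A game of value $1$ is $K$-consistent for every $K$. One can decide $K$-consistency in time $N^{O(K+D(D+1)^w)}$. If $|X_v|\le k$ for all $v$, one can decide it in time $N^{O(K+k)}$.

*Proof.* For the first statement, restrict the satisfying function to $S$. For the others, enumerate $S$, $a$, $v$ and the label of $v$. The label is given by at most $D(D+1)^w$ coefficients, or by $k$ values. Check that it lies in $\Sigma_v$. The existence of $f$ is then a system of linear equations. ∎

## 4 Proof of the main theorem

### 4.1 From lists to labelings

**Lemma 4.1.** Let $G$ be a game of type $(w,D)$ and size $N$. Suppose that each vertex $v$ has a list $\Lambda(v)$ of at most $\ell$ subsets of $X$, each of size at most $\rho$. Suppose that for every edge $e=uv$ and every $x\in T_e$, some $S\in\Lambda(u)\cap\Lambda(v)$ has $x\in\mathrm{cl}_D(S)$. Let $r\ge1$ be an integer. If $G$ is $\rho\ell N^{1/r}$-consistent, then
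$$\mathrm{val}(G)\ge(\ell+1)^{-2r}.$$

*Proof.* For $e=uv$ put $\Lambda_e=\Lambda(u)\cap\Lambda(v)$. For a family $\sigma$ of subsets of $X$, let $m(\sigma)$ be the number of edges with $\sigma\subseteq\Lambda_e$.

When $m(\sigma)>0$, call a set $S$ *$\sigma$-heavy* if $m(\sigma\cup\{S\})\ge N^{-1/r}m(\sigma)$. Since $\sum_Sm(\sigma\cup\{S\})\le\ell\, m(\sigma)$, at most $\ell N^{1/r}$ sets are $\sigma$-heavy. Let $W_\sigma$ be their union, and let $a_\sigma:W_\sigma\to\mathbb F$ be the assignment provided by consistency.

For an edge $e$, choose $\sigma_e\subseteq\Lambda_e$ maximal under inclusion subject to
$$m(\sigma_e)\le N^{1-|\sigma_e|/r}.$$
The empty family qualifies. Since $m(\sigma_e)\ge1$, we have $|\sigma_e|\le r$. Members of $\sigma_e$ are $\sigma_e$-heavy. By maximality, every other $S\in\Lambda_e$ satisfies
$$m(\sigma_e\cup\{S\})>N^{1-(|\sigma_e|+1)/r}\ge N^{-1/r}m(\sigma_e),$$
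so it is heavy as well. Therefore $T_e\subseteq\mathrm{cl}_D(W_{\sigma_e})$.

Each vertex $v$ now independently picks a uniformly random subfamily $\sigma\subseteq\Lambda(v)$ of size at most $r$. There are at most $(\ell+1)^r$ choices. If $m(\sigma)>0$, the vertex takes a label $f_v|_{X_v}\in\Sigma_v$, where $f_v\in\mathcal C_D$ extends $a_\sigma$. Otherwise it takes any allowed label.

With probability at least $(\ell+1)^{-2r}$, both ends of $e=uv$ pick $\sigma_e$. Then $f_u-f_v\in\mathcal C_D$ vanishes on $W_{\sigma_e}$, hence on $T_e$, and $e$ is satisfied. ∎

*Proof of Proposition 1.4.* Regard each variable of $X_v$ as a patch, and let $\Lambda(v)$ consist of the singletons in $X_v$. By Lemma 4.1, a $kN^{1/r}$-consistent game has value at least $(k+1)^{-2r}$. Apply Claim 3.5. ∎

### 4.2 Consistent games have large value

**Theorem 4.2** (Main). For every $w\ge1$ and $\delta\in(0,1)$ there is $\alpha>0$ such that the following holds for all large $N$. Every $N^\delta$-consistent game of size $N$ and type $(w,D)$, with $D\le N^\alpha$, has value at least $N^{-\delta}$.

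*Proof, assuming Theorem 1.3.* Let $r=\lceil2/\delta\rceil$ and $\varepsilon=\delta/(10r)$. Take $\alpha\le\varepsilon$ small enough for Theorem 1.3. Let $\Lambda(v)$ be the union of the lists of the patches of $v$.

A variable in $T_{uv}$ lies in a patch of $u$ and in a patch of $v$. So Lemma 4.1 applies with $\ell=N^{2\varepsilon}$ and $\rho=N^\varepsilon$. We have $\rho\ell N^{1/r}\le N^{3\varepsilon+\delta/2}\le N^\delta$. For large $N$ we also have $(\ell+1)^{2r}\le N^{6\varepsilon r}\le N^\delta$. ∎

*Proof of Theorem 1.1.* We may assume that $\delta<1$ and that $N$ is large. Use Theorem 4.2 with $\delta/2$, and decrease $\alpha$ so that $D(D+1)^w\le N^{\delta/2}$. Accept if and only if $G$ is $N^{\delta/2}$-consistent. Games of value $1$ are accepted, and accepted games have value at least $N^{-\delta/2}$. By Claim 3.5 the running time is $N^{O(N^{\delta/2})}=O(2^{N^\delta})$. ∎

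*Proof of Corollary 1.2.* Let the games have size $N=n^C$ and soundness error at most $n^{-c}$. Apply Theorem 1.1 with $\delta<\min(c,\gamma)/C$. The condition $D\le N^\alpha$ holds for all large $n$. ∎

## 5 Short walks have small rank

In this section we fix a $w$-dimensional patch system of size $N$ and a distribution $\mu$ on pairs $(P,x)$ with $x\in P$. We write $\mu_P$ for the law of $x$ given $P$, chosen arbitrarily if $P$ has probability zero. We write $\pi$ for the law of $x$. A polynomial *vanishes at* $x\in P$ if it vanishes at $\iota_P(x)$.

### 5.1 Cutting patches into cells

**Lemma 5.1.** Let $\eta\in(0,1)$, and let $b,D\ge2$ be integers. There is an integer $\Delta$ with $D\le\Delta\le D^{C(w,\eta,b)}$ and a partition of each patch into at most $\Delta$ *cells*, as follows. Each cell $Y\subseteq P$ has a subset $Y^\circ\subseteq Y$, and an irreducible variety $Z_Y\supseteq\iota_P(Y)$ of degree at most $\Delta$, such that:

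1. If $(P,x)\sim\mu$ and $Y$ is the cell of $P$ containing $x$, then $\Pr[x\notin Y^\circ]\le\eta$.
2. If a polynomial of degree at most $\Delta^b$ vanishes on a subset of $Y^\circ$ of $\mu_P$-measure at least $\Delta^{-b}$, then it vanishes on $Z_Y$.

*Proof.* Put $\Delta_0=D$ and $\Delta_{i+1}=\Delta_i^{2b+2}$. We refine the partitions in stages. At the start of stage $i$, the degrees of the varieties in each patch will sum to at most $\Delta_i$. Initially each patch is one cell, with variety $\overline{\mathbb F}^{\,w}$.

In stage $i$, repeat the following in each patch while possible. Find a cell $Y$ that existed at the start of the stage, and a polynomial $g$ of degree at most $\Delta_i^b$, such that $g$ is not identically zero on $Z_Y$ but vanishes on measure at least $\Delta_i^{-b}$ of the variables still in $Y$. Move these variables out of $Y$ into new cells, whose varieties are the irreducible components of $Z_Y\cap\{g=0\}$. Empty cells are discarded.

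This happens at most $\Delta_i^b$ times in each patch. By Fact 2.1, the total degree afterwards is at most $\Delta_i+\Delta_i^b\cdot\Delta_i^{b+1}\le\Delta_{i+1}$.

Whenever a variable is moved in a patch, the dimension of its variety drops. So each pair $(P,x)$ is moved at most $w$ times. Among the first $\lceil w/\eta\rceil$ stages there is therefore a stage $i$ in which the moved pairs have $\mu$-measure at most $\eta$.

Take $\Delta=\Delta_i$ and the cells at the start of that stage. Let $Y^\circ$ be what remains of $Y$ at its end. Item 2 holds because the stage terminated. ∎

Fix such a partition. Cells of different patches are regarded as different, so $\mu$ gives a random pair $(Y,x)$.

**Definition 5.2** (Cell walk). A step of the cell walk from $x$ samples a cell $Y$ from its conditional law given $x$. It then samples a fresh variable $x'$ from its conditional law given $Y$.

The walk is reversible with stationary law $\pi$. If $x\sim\pi$, then $(Y,x')$ has the same law as $(Y,x)$.

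### 5.2 One step of the walk

For integers $L,d\ge1$ put
$$d^+=\big(2(d\Delta+1)\big)^L\,d .$$

**Lemma 5.3** (Main lemma). Suppose $d^+\le\Delta^b$. Let $c$ be a random variable with finite range, jointly distributed with $x\sim\pi$. For each value of $c$ let $S_c\subseteq X$ have size at most $\rho$, where $\rho\ge1$. Let $x'$ be obtained from $x$ by a step of the cell walk. Then there are sets $S'_c$ with
$$|S'_c|\le3L\,N^{1/L}(d+1)^w\rho$$
such that
$$\Pr[x'\notin\mathrm{cl}_d(S'_c)]\le\Pr[x\notin\mathrm{cl}_{d^+}(S_c)]+2\eta+L/\Delta .$$

*Proof.* Put
$$j=d\Delta+1,\qquad\kappa=\lceil2\rho N^{1/L}\rceil,\qquad d_r=(2j)^{L-r}d\quad(0\le r\le L).$$
Then $d_0=d^+$, and $jd_{r+1}+d\le d_r\le\Delta^b$ for $r<L$.

We construct sets $A_0,\dots,A_L\subseteq X$ with
$$|A_r|\le2^{-r}N^{1-r/L},\tag{5.1}$$
and we write $X_r=\mathrm{cl}_{d_r}(A_r)$. We start from $A_0=X$. Note that (5.1) forces $A_L=\emptyset$, and hence $X_L=\emptyset$.

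**Constructing $A_{r+1}$.** We need three definitions.

- A cell $Y\subseteq P$ is *$r$-rich* if $\mu_P(Y^\circ\cap X_r)\ge\Delta^{-b}$.
- Given $A\subseteq X$, a cell is *live for $c$* if it is $r$-rich and contains a variable of $\mathrm{cl}_{d_{r+1}}(S_c)\setminus\mathrm{cl}_{d_{r+1}}(A)$.
- A sequence of cells $Y_1,Y_2,\dots$ is *independent* if $Y_l^\circ\not\subseteq\mathrm{cl}_d(Y_1^\circ\cup\dots\cup Y_{l-1}^\circ)$ for every $l$.

Start with $A=\emptyset$. While some $c$ has an independent sequence of $\kappa$ live cells, replace $A$ by $A\cup S_c$. Let $A_{r+1}$ be the final set.

To count the replacements, let $\mathcal J(A)\subseteq\mathbb F^{X_r}$ be the span of the restrictions to $X_r$ of all products
$$f_1\cdots f_j\,g,\qquad f_1,\dots,f_j\in\mathcal C_{d_{r+1}}\text{ vanishing on }A,\quad g\in\mathcal C_d .$$
These products lie in $\mathcal C_{d_r}$, so $\dim\mathcal J(A)\le|A_r|$. The space $\mathcal J(A)$ shrinks as $A$ grows.

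**Claim 5.4.** Each replacement decreases $\dim\mathcal J(A)$ by at least $\kappa$.

*Proof.* Let $Y_1,\dots,Y_\kappa$ be independent and live for $c$. For each $l$ make the following choices.

- By liveness, choose $x_l\in Y_l\cap\mathrm{cl}_{d_{r+1}}(S_c)$, and $f_l\in\mathcal C_{d_{r+1}}$ that vanishes on $A$ and has $f_l(x_l)\ne0$.
- By independence, choose $g_l\in\mathcal C_d$ that vanishes on $Y_1^\circ\cup\dots\cup Y_{l-1}^\circ$ but not on all of $Y_l^\circ$.

The restrictions to $X_r$ of the functions $f_l^{\,j}g_l$ lie in $\mathcal J(A)$. We show that they are linearly independent modulo $\mathcal J(A\cup S_c)$.

Suppose that $\sum_la_lf_l^{\,j}g_l=h$ on $X_r$, where $h\in\mathcal J(A\cup S_c)$ and some $a_l$ is nonzero. Let $l$ be the first such index. The later functions $g_{l'}$ vanish on $Y_l^\circ$, so
$$a_lf_l^{\,j}g_l=h\qquad\text{on }Y_l^\circ\cap X_r .$$

Let $P$ be the patch of $Y_l$, and put $p=\iota_P(x_l)\in Z_{Y_l}$. Write $h$ as a linear combination of products as in the definition of $\mathcal J(A\cup S_c)$. Replace $f_l$, $g_l$ and every factor of these products by a polynomial that represents it on $P$, within its degree bound. This gives polynomials $\hat f,\hat g,\hat h$.

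Each product in $h$ has $j$ factors from $\mathcal C_{d_{r+1}}$ that vanish on $S_c$. These factors vanish at $x_l$, so $\hat h\in\mathfrak m_p^j$.

The polynomial $a_l\hat f^{\,j}\hat g-\hat h$ has degree at most $d_r\le\Delta^b$ and vanishes on $Y_l^\circ\cap X_r$. Since $Y_l$ is $r$-rich, Lemma 5.1 shows that it vanishes on $Z_{Y_l}$. We have $\hat f(p)\ne0$ and $j>d\Delta$, so Claim 2.2 gives $\hat g=0$ on $Z_{Y_l}$. Then $g_l$ vanishes on $Y_l$, contrary to its choice. ∎

There are thus at most $|A_r|/\kappa$ replacements. Hence
$$|A_{r+1}|\le\rho|A_r|/\kappa\le|A_r|/(2N^{1/L}),$$
which proves (5.1).

**The sets $S'_c$.** After constructing $A_{r+1}$, choose for each $c$ an independent sequence of live cells that cannot be extended. It has fewer than $\kappa$ members. For each member $Y$, choose at most $(d+1)^w$ variables whose $d$-closure contains $Y^\circ$.

Let $S'_c$ consist of all variables chosen for $c$, over $r=0,\dots,L-1$. It has at most $L\kappa(d+1)^w$ elements, and $\kappa\le3\rho N^{1/L}$. Since the sequences cannot be extended,
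$$Y\text{ is live for }c\text{ at the end of some round }r\quad\Longrightarrow\quad Y^\circ\subseteq\mathrm{cl}_d(S'_c).\tag{5.2}$$

**The probability of failure.** Let $Y$ be the cell used in the step from $x$ to $x'$. Consider three bad events.

1. $x\notin\mathrm{cl}_{d^+}(S_c)$.
2. $x\notin Y^\circ$ or $x'\notin Y^\circ$. This has probability at most $2\eta$.
3. For some $r<L$, we have $x\in Y^\circ\cap X_r$ but $Y$ is not $r$-rich. A patch has at most $\Delta$ cells, so this has probability at most $L\Delta^{1-b}\le L/\Delta$.

Suppose that none of them occurs. Since $x\in X_0$ and $X_L=\emptyset$, there is an $r<L$ with $x\in X_r\setminus X_{r+1}$. The cell $Y$ is $r$-rich. It contains $x$, which lies in $\mathrm{cl}_{d^+}(S_c)\subseteq\mathrm{cl}_{d_{r+1}}(S_c)$ and not in $\mathrm{cl}_{d_{r+1}}(A_{r+1})$. So $Y$ is live for $c$ at the end of round $r$. By (5.2), $x'\in Y^\circ\subseteq\mathrm{cl}_d(S'_c)$. ∎

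### 5.3 Several steps

Given $w$ and $\varepsilon\in(0,1)$, fix the constants
$$J=\lceil32/\varepsilon\rceil,\qquad L=\lceil2J/\varepsilon\rceil,\qquad\eta=\frac1{16J},\qquad b=(4L)^J .$$
Apply Lemma 5.1 with $D=\lfloor N^\alpha\rfloor$. Since $D\le\Delta\le D^{C(w,\eta,b)}$, we can choose $\alpha=\alpha(w,\varepsilon)>0$ so that for all large $N$, and for every $\mu$,
$$\Delta\ge8JL,\qquad\big(3L(2\Delta^b)^w\big)^J\le N^{\varepsilon/2},\qquad4e^8\Delta^8\le N^{\varepsilon/4}.\tag{5.3}$$

**Proposition 5.5.** Let $x_0,x_1,\dots$ be the stationary cell walk, and let $0\le i\le J$. There are sets $S_c\subseteq X$ of size at most $N^\varepsilon$, one for each $c\in X$, such that
$$\Pr[x_i\in\mathrm{cl}_D(S_{x_0})]\ge3/4 .$$

*Proof.* Define degrees backwards by $e_i=D$ and $e_{k-1}=e_k^+$. If $d\le\Delta^a$ with $a\ge1$, then
$$d^+\le(d\Delta^2)^Ld\le\Delta^{4La}.$$
So every $e_k$ is at most $\Delta^{(4L)^J}=\Delta^b$.

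Let $c=x_0$ and start from $S_c=\{c\}$, so that $x_0\in\mathrm{cl}_{e_0}(S_c)$ always. For $k=1,\dots,i$, apply Lemma 5.3 with $d=e_k$ to the step from $x_{k-1}$ to $x_k$. By (5.3), the final sets have size at most
$$N^{J/L}\big(3L(2\Delta^b)^w\big)^J\le N^\varepsilon,$$
and the failure probability is at most $J(2\eta+L/\Delta)\le1/4$. ∎

## 6 Proof of the covering theorem

We may assume $\varepsilon<1$, and we keep the parameters of Section 5.3. Raising $D$ only shrinks closures, so it suffices to treat $D=\lfloor N^\alpha\rfloor$. A *triple* is $(P,x,P')$ with $x\in P\cap P'$. We first cover a noticeable fraction of the triples using one set per patch.

**Proposition 6.1.** For every distribution on triples, one can assign to each patch $P$ a set $S(P)$ of size at most $N^\varepsilon$ so that
$$\Pr\big[S(P)=S(P')\text{ and }x\in\mathrm{cl}_D(S(P))\big]\ge N^{-\varepsilon/2}.$$

*Proof.* The event is symmetric in $P$ and $P'$, so we may symmetrize the distribution. Let $\mu$ be the law of $(P,x)$, and form the cells and the cell walk for $\mu$.

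Put $H_i=H(x_i\mid x_0)$. Since $H_0=0$ and $H_J\le\ln N$, there is an $i<J$ with
$$H_{i+1}-H_i\le(\ln N)/J .$$
Take the sets $S_c$ of Proposition 5.5 for this $i$.

Sample a triple $(P,x,P')$, and let $c$ be the end of a fresh $i$-step walk from $x$. By reversibility, $(c,x)$ has the law of $(x_0,x_i)$. Thus
$$\Pr[x\in\mathrm{cl}_D(S_c)]\ge3/4.\tag{6.1}$$

Let $Y$ be the cell of $P$ containing $x$. It determines $P$, and it takes at most $\Delta$ values given $P$. Let $x_{-1}$ be a fresh variable sampled given $Y$. Then $c$ is the end of an $(i+1)$-step walk from $x_{-1}$, and it is independent of $x_{-1}$ given $Y$. Hence $H(c\mid Y)\le H(c\mid x_{-1})=H_{i+1}$. Also $H(c\mid x,Y)=H_i$. Therefore
$$I(c;x\mid P)=I(c;Y\mid P)+I(c;x\mid Y)\le\ln\Delta+\frac{\ln N}{J}=:\lambda .$$

Write $p_x$ and $p_P$ for the laws of $c$ given $x$ and given $P$. Then $I(c;x\mid P)=\mathbb E\,\mathrm{KL}(p_x\|p_P)$. Put $T=e^{8(\lambda+1)}$. By Fact 2.3, averaged over $(P,x)$,
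$$\Pr[p_x(c)>Tp_P(c)]\le1/8 .$$
By symmetry the same holds for $P'$. Together with (6.1), with probability at least $1/2$ we have both
$$x\in\mathrm{cl}_D(S_c)\qquad\text{and}\qquad\min(p_P(c),p_{P'}(c))\ge p_x(c)/T .$$
Given the triple, $c$ has law $p_x$. It follows that
$$\mathop{\mathbb E}_{(P,x,P')}\ \sum_{c:\ x\in\mathrm{cl}_D(S_c)}\min\big(p_P(c),p_{P'}(c)\big)\ge\frac1{2T}.$$

Couple the distributions $p_P$ as in Fact 2.4, obtaining a sample $c_P$ for each patch of positive probability. Put $S(P)=S_{c_P}$, and put $S(P)=\emptyset$ for the other patches. The expected probability of the required event is at least $1/(4T)$. By (5.3),
$$4T=4e^8\Delta^8N^{8/J}\le N^{\varepsilon/2}.$$
Some outcome of the coupling achieves the expectation. ∎

*Proof of Theorem 1.3.* Start with empty lists. Call a triple $(P,x,P')$ *covered* if some $S\in\Lambda(P)\cap\Lambda(P')$ has $x\in\mathrm{cl}_D(S)$. While uncovered triples remain, apply Proposition 6.1 to the uniform distribution on them, and add $S(P)$ to $\Lambda(P)$ for every patch $P$.

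There are at most $N^2$ triples. Each round covers at least an $N^{-\varepsilon/2}$ fraction of those that remain. So the process ends after at most $2N^{\varepsilon/2}\ln N+1$ rounds, which is at most $N^\varepsilon$ for large $N$. ∎
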